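# A linear bound for the number of zeros of pseudo-Abelian integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Darboux function $\prod p_j^{\lambda_j}$ with arbitrary real exponents, in any number of variables. We prove that the integral of an admissible form of degree $m$ over a family of compact level components has at most $Cm$ isolated zeros, counted with multiplicity. The constant $C$ depends only on the dimension, the degrees of the $p_j$, and the exponents. The hypersurfaces $p_j=0$ may have arbitrary singularities. Linear growth in $m$ is optimal.

## 1. Introduction

### 1.1. The problem

Fix $d\ge2$ and positive integers $e_1,\dots,e_n$. Let $p=(p_1,\dots,p_n)$ be nonzero real polynomials in $d$ variables with $\deg p_j\le e_j$. For $\lambda\in\mathbb R^n$ put $\theta=\sum\lambda_j\,dp_j/p_j$.

A *family of ovals* is a continuous family $\Lambda_x$, with $x$ in an open interval $J$, of oriented compact components of the level sets
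$$\Big\{\sum\lambda_j\log|p_j|=x\Big\}\subset\mathbb R^d\setminus\{p_1\cdots p_n=0\}$$
on which $\theta$ does not vanish. A *pseudo-Abelian integral of degree at most $m$* is a function
$$I(x)=\int_{\Lambda_x}\omega,\qquad \omega=\frac{\eta}{(p_1\cdots p_n)^l},\qquad 0\le l\le m,$$
where $\eta$ is a real polynomial $(d-1)$-form of degree at most $m$. Let $Z(p,\lambda,m)$ be the supremum of the number of isolated zeros, counted with multiplicity, over all such integrals.

For $d=2$, $I$ is the Poincaré–Pontryagin integral of the perturbation $\theta+\varepsilon\omega=0$.

### 1.2. Known results

For planar Abelian integrals, Varchenko and Khovanskii proved uniform finiteness [V, K]. Petrov and Khovanskii proved a bound linear in $m$; see [BD]. Explicit bounds are due to Binyamini, Novikov and Yakovenko [BNY], and explicit linear bounds to Binyamini and Dor [BD]. These results use the finite rank of the monodromy representation, which is lost when the exponents are incommensurable.

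For planar pseudo-Abelian integrals, Novikov [N] and Bobieński–Mardešić [BM] proved local boundedness in $(p,\lambda,\omega)$ near a polycycle formed by smooth transversal curves. Particular degenerations were treated in [B, BMN1, BMN2, Br]. None of these results gives a rate in $m$.

A recent OpenAI manuscript [O] asserts that the Hilbert numbers $H(k)$ are finite. Sign changes of $I$ produce limit cycles, and zeros of even order can be split by adding $\pm\varepsilon z_1dz_2$ to $\omega$. Thus [O] gives, for $d=2$, a bound $H(O(m))$ for the number of distinct zeros, uniform in $p$ and $\lambda$. This route cannot give a linear bound, since $H(k)$ grows at least like $k^4$ [L].

### 1.3. The new result

Put $\lambda_0=-\sum e_j\lambda_j$. Call $(p,\lambda)$ *transversal* if both of the following hold:

- $\lambda_0,\dots,\lambda_n$ are nonzero.
- The hyperplane at infinity and the degree $e_j$ homogenizations of the $p_j$ define smooth hypersurfaces with normal crossings in $\mathbb{CP}^d$.

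**Theorem 1.** Fix $d$ and $e_1,\dots,e_n$.

**(a)** For every $\lambda^*\in\mathbb R^n\setminus\{0\}$ there is a constant $C$ such that
$$Z(p,\lambda^*,m)\le Cm\qquad\text{for all }p\text{ and all }m\ge1.$$
One constant works for all $\lambda$ sufficiently close to $\lambda^*$ that satisfy every integer linear relation satisfied by $\lambda^*$.

**(b)** If $(p^*,\lambda^*)$ is transversal, there is a constant $C$ such that $Z(p,\lambda,m)\le Cm$ for all $m\ge1$ and all $(p,\lambda)$ sufficiently close to $(p^*,\lambda^*)$.

Applying (a) at the vectors with rationally independent coordinates gives the following.

**Corollary.** There is a closed set $B\subset\mathbb R^n$ of measure zero, contained in the union of the rational hyperplanes, with the following property. For every compact $K\subset\mathbb R^n\setminus B$, we have $Z(p,\lambda,m)\le C_Km$ for all $\lambda\in K$, all $p$ and all $m\ge1$.

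The order of growth is optimal. Take $p_j=j-|z|^2$, any positive exponents, and $\omega=P(|z|^2)z_1\,dz_2\wedge\dots\wedge dz_d$. A suitable polynomial $P$ gives $\lfloor(m-1)/2\rfloor$ zeros.

Theorem 1 extends the Petrov–Khovanskii theorem to Darboux functions. To my knowledge, no rate in $m$ was known for general pseudo-Abelian integrals, even for one fixed generic planar system. Part (a) also needs no transversality, covers whole families of ovals, counts multiplicities, and holds in every dimension.

There are two limitations. The constant is not effective. Also, I do not prove that it stays bounded when $\lambda$ approaches a resonance from outside while $(p,\lambda)$ approaches a non-transversal pair. In that regime the qualitative planar results of [N, O] are not superseded. In particular, [N] needs only real transversality.

### 1.4. Method

The main step bounds the doubling exponents of all analytic continuations of $I$ by $O(m)$. A continuation that violates this bound leads to a much larger one that also violates it. The Noetherian property of a group ring shows that this cannot go on forever.

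The zeros are then counted with Petrov's argument, in the form used in [N, BM]. Sections 3 and 4 carry this out for an abstract class of functions. Section 5 shows that pseudo-Abelian integrals belong to that class.

## 2. Conventions and quoted results

We argue by contradiction, with a sequence of counterexamples indexed by $\nu\in\mathbb N$. Fix a nonprincipal ultrafilter on $\mathbb N$. **All numbers, points and functions may depend on $\nu$ unless they are called fixed.** A statement holds if it holds on a set of indices in the ultrafilter.

We write $A=O(B)$ if $|A|\le CB$ for some fixed $C$, and $A\ll B$ if $|A|\le cB$ for every fixed $c>0$. We write $A\asymp B$ if $A=O(B)$ and $B=O(A)$. For positive $A,B$, either $A=O(B)$ or $B\ll A$. A quantity with values in a fixed finite set is fixed.

Finite sets have fixed cardinality, and linear combinations have fixed coefficients, unless we are working with an individual $\nu$. The letters $C,c$ denote fixed positive constants. A constant $C_\nu$ may depend arbitrarily on $\nu$.

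Besides classical function theory and Morse–Picard–Lefschetz theory, we use three results.

**(T1) O-minimality [W, D].** Sets definable in $\mathbb R_{\exp}$ admit finite cell decompositions and triangulations. A definable family of sets with finitely many marked subsets is definably trivial over each cell of some finite decomposition of its base. The same holds in the semialgebraic category.

In particular, a continuous branch of the argument of a continuous, definable, nowhere vanishing function is bounded. Indeed, the domain splits into finitely many connected sets on each of which the function stays in one quadrant.

**(T2) Small points on tori [Z].** Let $Y\subset\mathbb G_m^r$ be a subvariety over $\overline{\mathbb Q}$. There are $\varepsilon>0$ and finitely many torsion cosets contained in $Y$ that contain all points of $Y(\overline{\mathbb Q})$ of Weil height less than $\varepsilon$.

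**(T3) Hodge theory [SZ].** Consider an algebraic family of smooth varieties of dimension $d-1$ over a curve. Off finitely many points, its homology has a flat weight filtration whose graded pieces are polarizable variations of Hodge structure. Their Hodge indices lie among $d$ consecutive integers.

## 3. Systems of functions

Let $\Gamma$ be a fixed free abelian group of finite rank. Let $h:\Gamma\to\mathbb R$ be a homomorphism with cyclic image, with $h(k)=O(1)$ for each fixed $k$. The group ring $\mathbb C[\Gamma]$ acts on functions by
$$T^kg(u)=g(u-ih(k)).$$
A fixed $k$ is *positive* if $h(k)\ge c$ for some fixed $c>0$. It is *negative* if $-k$ is positive.

Take finitely many vertical lines $\operatorname{Re}u=a_j$, with $a_1<\dots<a_q$ and $q\ge1$. They cut the plane into open strips $S_0,\dots,S_q$. A strip is *wide* if its width is $\gg1$ or infinite. Let $m\ge1$.

A **system** consists of finitely generated $\mathbb C[\Gamma]$-modules $\mathcal M_j$ of holomorphic functions on $S_j$ with the following five properties.

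**(S1) Continuation.** Let $g\in\mathcal M_j$ and let $Y$ be fixed. Finitely many points cut $\partial S_j\cap\{|\operatorname{Im}u|<Y\}$ into intervals, across each of which $g$ continues to an element of the adjacent module.

**(S2) Difference equations.** Each $\mathcal M_j$ is annihilated by elements $Q^\pm\in\mathbb C[\Gamma]$, where $Q^+-1$ has only positive exponents and $Q^--1$ has only negative exponents.

**(S3) Wide strips.** If $S_j$ is wide, then $\mathcal M_j$ is annihilated by a finite product of binomials $T^k-1$ with $k$ positive.

**(S4) Local models.** Let $b$ lie on one of the lines, with $\operatorname{Im}b=O(1)$ and $\operatorname{dist}(b,S_j)\ll1$. Then each $g\in\mathcal M_j$ belongs to a *local model at $b$*. A local model consists of:

- a disc $\mathbb D$ of fixed radius centred at $b$;
- a finite set $\Sigma$ of points on the lines, at distance $\ll1$ from $b$;
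- finite-dimensional spaces $V_i\subset\mathcal M_i$, one for each strip meeting $\mathbb D$.

These data satisfy two conditions.

1. Elements of $V_i$ continue across every point of $(\partial S_i\cap\mathbb D)\setminus\Sigma$ to elements of the adjacent space.
2. Let $r_1<|u-\sigma|<r_2$ be an annulus in $\mathbb D\setminus\Sigma$, centred on a line, with $0\le r_1\ll r_2$. Its monodromy $M$ on these spaces satisfies $(M^\ell-1)^\ell=0$ for some fixed $\ell\ge1$.

We may always add $b$ to $\Sigma$.

**(S5) Growth.** For $g\in\mathcal M_j$ and fixed $Y$,
$$|g(u)|\le C_\nu e^{Cm|\operatorname{Re}u|}\qquad(u\in S_j,\ |\operatorname{Im}u|\le Y).$$

**Theorem 2.** In a system, a nonzero $g\in\mathcal M_j$ that is real on $S_j\cap\mathbb R$ has $O(m)$ zeros there, counted with multiplicity.

## 4. Proof of Theorem 2

### 4.1. A three-lines lemma

Write $R_\kappa G(w)=G(w+i\kappa)$. An *end function* of length $L$, where $1\ll L\le\infty$, is a function $G$ with the following properties:

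- It is holomorphic near $\{0\le\operatorname{Re}w\le L\}$.
- It is annihilated by a finite product $\prod_l(R_{\kappa_l}-1)$, with commensurable positive $\kappa_l\asymp1$.
- If $L=\infty$, then $|G(w)|\le C_\nu e^{Cm\operatorname{Re}w}$ on each horizontal half-strip of fixed height.

For a fixed $A\ge\sum\kappa_l$, put $\Phi(s)=\max_{|y|\le A}|G(s+iy)|$. By the difference equation, changing $A$ changes $\Phi$ by a bounded factor, uniformly in $s$.

**Lemma 1.** Let $\alpha$ be real, with $|e^{i\alpha\kappa_l}-1|\asymp1$ for all $l$. For finite $s'$ with $1\ll s'\le L$,
$$\max_{0\le s\le s'}\Phi(s)e^{-\alpha s}=O\big(\Phi(0)+\Phi(s')e^{-\alpha s'}\big).$$

*Proof.* Normalize the maximum to be $1$, and let it be attained at $s_*$. Suppose both end values are $\ll1$.

The function $\tilde G=Ge^{-\alpha w}$ is $O(1)$ on each rectangle $[0,s']\times[-A',A']$ with $A'$ fixed. It is $\ll1$ on the vertical sides. By the two-constants theorem, $s_*\gg1$ and $s'-s_*\gg1$.

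By Montel's theorem, $\tilde G(s_*+w)$ converges along the ultrafilter to a nonzero entire function that is bounded on horizontal strips. The limit is annihilated by a product $\prod(R_{\kappa_l^*}-\zeta_l)$, where $\kappa_l^*>0$, $|\zeta_l|=1$ and $\zeta_l\neq1$.

Apply the factors one at a time. The last nonzero function $H$ obtained satisfies $H(w+i\kappa_l^*)=\zeta_lH(w)$ for some $l$. It is therefore bounded, hence constant, which contradicts $\zeta_l\ne1$. ∎

Given finitely many $\kappa_l\asymp1$, every interval of length one contains an admissible $\alpha$.

### 4.2. Places, patches and ends

A *place* is a pair $(b,\rho)$, where $b$ lies on one of the lines, $\operatorname{Im}b=O(1)$ and $0<\rho=O(1)$. We identify $(b,\rho)$ with $(b',\rho')$ if $\rho\asymp\rho'$ and $b-b'=O(\rho)$. A place is *large* if $\rho\asymp1$, and *small* otherwise. There are only finitely many large places.

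A *patch* at $(b,\rho)$ is a pair $(g,D)$ such that:

- $D$ is a disc of radius $\asymp\rho$ whose centre is within $O(\rho)$ of $b$;
- $g\not\equiv0$ is holomorphic on the concentric disc $2D$;
- on each nonempty $2D\cap S_j$, the function $g$ agrees with an element of $\mathcal M_j$.

The *size* of the patch is $\sup_D|g|$. Two patches at a place are adjacent if their discs meet and their functions agree on the overlap. A *class* is an equivalence class of patches under finite chains of adjacencies. By (S4), every class at a small place lies in a local model.

End functions arise in two ways.

- For an element of the module of a wide strip $S_j$, substitute $u=a_j+1+w$ or $u=a_{j+1}-1-w$. The length is the width minus $2$.
- For an element of a local model and an annulus as in (S4), substitute $u=\sigma+\frac12r_2e^{-w}$ or, if $r_1>0$, $u=\sigma+2r_1e^w$. The length is $\log(r_2/4r_1)$.

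These are end functions by (S3)–(S5). The region $w=O(1)$ is covered by patches of one class, and we call $G$ an *end* of that class. If $L<\infty$, the region $L-w=O(1)$ is also covered by patches of one class, the *far class* of the end.

The next lemma is where finite generation enters.

**Lemma 2.** Let $\mathcal U$ be any nonempty collection of classes at one place $(b,\rho)$. If the place is small, assume that they all lie in one local model with $b\in\Sigma$. Then there are finitely many patches and finitely many ends $G_e$, belonging to classes in $\mathcal U$, such that every patch of every class in $\mathcal U$ has size
$$O\big(M_0+\max_e\Phi_e(s)\big)\quad\text{for some }s=O(1).$$
Here $M_0$ is the largest size of the chosen patches.

Each far class lies either at a large place, or in a local model at a place $(\sigma,|\sigma-\sigma'|)$ with $\sigma,\sigma'\in\Sigma$. If $(b,\rho)$ is small, this is the given local model.

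*Proof.* **Generators.** Call a strip *thick* if it contains a disc of radius $\asymp\rho$ within $O(\rho)$ of $b$. Every point within $O(\rho)$ of $b$ is at distance $\ll\rho$ from a thick strip.

For each thick strip $S_j$, consider the elements of $\mathcal M_j$ given by those patches $(g,D)$ in the classes of $\mathcal U$ for which $2D\subset S_j$. At a large place, choose finitely many of them that generate the same $\mathbb C[\Gamma]$-module. This is possible because $\mathbb C[\Gamma]$ is Noetherian. At a small place, choose finitely many that span the same subspace of $V_j$. Denote all the chosen functions by $g_i$, and their strips by $S^{(i)}$.

Fix $Y>|\operatorname{Im}b|+1$ exceeding $|h(k)|$ for every exponent $k$ of the polynomials $Q^\pm$. There is a finite set $H_i$ such that $g_i$ extends to a patch of its own class around every point $u$ satisfying
$$u-b=O(\rho),\quad|\operatorname{Im}u|\le Y,\quad\operatorname{dist}(u,S^{(i)})\ll\rho,\quad\rho=O(\operatorname{dist}(u,H_i)).\tag{1}$$
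At a small place take $H_i=\Sigma$. At a large place, repeated use of (S1) continues $g_i$ horizontally at all heights in $(-Y-1,Y+1)$ except finitely many. Take for $H_i$ the points of $\partial S^{(i)}$ at the exceptional heights.

**Reduction to the generators.** We show that any patch $(g,D)$ in a class of $\mathcal U$ has size $O(|g_i(u')|)$, for some $i$ and some $u'$ satisfying (1).

Let $u\in\frac32D$, and let $S$ be a thick strip at distance $\ll\rho$ from $u$. Then $2D\cap S$ contains a disc of radius $\asymp\rho$. Hence on $S$
$$g=\sum c_{ik}T^kg_i,\tag{2}$$
with only $k=0$ occurring at a small place.

If $\operatorname{Im}u-h(k)>Y$, replace $T^k$ by $T^k(1-Q^+)$. If $\operatorname{Im}u-h(k)<-Y$, use $Q^-$ instead. After a bounded number of steps, all terms satisfy $|\operatorname{Im}u-h(k)|\le Y$. As $u$ ranges over $\frac32D$, only finitely many expressions (2) arise.

Choose a concentric circle between $\partial D$ and $\partial(\frac32D)$ at distance at least $c\rho$ from all the resulting sets $H_i+ih(k)$. Let $u$ be a maximum point of $|g|$ on this circle. Both sides of (2) continue to $u$, and each point $u-ih(k)$ satisfies (1). The maximum principle proves the claim.

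**Choice of ends.** For each $g_i$ take the following ends, with $c$ small and $C$ large.

- *Inner ends.* Let $\sigma\in H_i$ be within $O(\rho)$ of $b$ and at distance $\ll\rho$ from $S^{(i)}$. If the place is large, first choose a local model at $\sigma$ containing $g_i$, with $\sigma\in\Sigma$. Use the annulus $r_1<|u-\sigma|<c\rho$, where $r_1\ge0$ is the largest distance $|\sigma'-\sigma|\ll\rho$ with $\sigma'\in\Sigma$.
- *Strip end.* If the place is large and $S^{(i)}$ is wide, use that strip.
- *Outer ends.* If the place is small, use the annulus $C\rho<|u-b|<r_2$. Here $r_2$ is the smallest distance $|\sigma'-b|\gg\rho$ with $\sigma'\in\Sigma$, or a small fixed number if there is none. The strip $S^{(i)}$ enters this annulus in at most two pieces. Take one end for each.

At a point satisfying (1) and lying in one of these ends, $|g_i|=O(\Phi_e(s))$ with $s=O(1)$. The remaining points satisfying (1) lie within $2C\rho$ of $b$ and at distance at least $c\rho/2$ from $H_i$. They are covered by finitely many patches. ∎

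### 4.3. The doubling estimate

Call a class *good* if the sizes of any two of its patches differ by a factor at most $e^{O(m)}$. Otherwise call it *bad*.

**Proposition 3.** Every class is good.

*Proof.* Write $\mathcal C\prec\mathcal C'$ if some patch of $\mathcal C'$ has size $\gg$ the size of each patch of $\mathcal C$. This relation is transitive.

**Step 1: every bad class $\mathcal C$ has a bad far class $\mathcal C'\succ\mathcal C$.** Apply Lemma 2 to $\{\mathcal C\}$. By adding finitely many patches, we may assume $M_0\ge\Phi_e(0)$ for all $e$.

Suppose first that $\Phi_e(s)\le M_0e^{O(m)}$ for all $e$ and all $s=O(1)$. Then every patch of $\mathcal C$ has size at most $M_0e^{O(m)}$. Join a patch of size $M_0$ to any other patch by a finite chain $(g,D_i)$. Each disc $\frac32D_i$ is covered by finitely many patches, so $|g|\le M_1=M_0e^{O(m)}$ on all these discs. The two-constants theorem gives
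$$\log\frac{M_1}{\sup_{D_{i+1}}|g|}\le C\log\frac{M_1}{\sup_{D_i}|g|}.$$
Thus every patch has size at least $M_0e^{-O(m)}$. So $\mathcal C$ is good, a contradiction.

Consequently $\log(\Phi_{e_0}(s_0)/M_0)\gg m$ for some end $e_0$ and some $s_0=O(1)$. Choose $\alpha$, admissible in Lemma 1 for all the ends, such that
$$m\ll\alpha\ll\log\big(\Phi_{e_0}(s_0)/M_0\big).$$
Let $E$ be the maximum of $\Phi_e(L_e)e^{-\alpha L_e}$ over the ends of finite length, with $E=0$ if there are none. On an infinite end, $\Phi_e(s')e^{-\alpha s'}\to0$ as $s'\to\infty$, because $\alpha\gg m$. Lemma 1 therefore gives
$$\Phi_e(s)=O\big((M_0+E)e^{\alpha s}\big)\quad\text{for all }e\text{ and }s.\tag{3}$$
Taking $e=e_0$ and $s=s_0$ shows that $E\gg M_0$.

Let $e$ be an end that attains $E$, let $L=L_e$, and let $\mathcal C'$ be its far class. By Lemma 2 and (3), each patch of $\mathcal C$ has size at most
$$Ee^{O(\alpha)}\ll Ee^{\alpha L}=\Phi_e(L).$$
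Hence $\mathcal C\prec\mathcal C'$. Moreover, (3) gives $\Phi_e(s)=O(e^{-\alpha}\Phi_e(L))$ for $L-2\le s\le L-1$. Since $\alpha\gg m$, the class $\mathcal C'$ is bad.

**Step 2: this cannot continue indefinitely.** If a bad class exists, Step 1 produces an infinite chain $\mathcal C_1\prec\mathcal C_2\prec\cdots$.

If infinitely many terms lie at large places, then infinitely many lie at the same large place. Otherwise, from some point on, the construction stays in one local model, at the finitely many places $(\sigma,|\sigma-\sigma'|)$. In both cases Lemma 2 applies to an infinite subchain $\mathcal U$.

The finitely many patches and ends it provides belong to classes $\mathcal C_i$ with $i\le i_0$. So each patch of a later member of $\mathcal U$ has size at most a fixed multiple of the size of some patch in one of these classes. This contradicts the definition of $\prec$. ∎

For every patch we now have $\sup_{\frac32D}|g|\le e^{O(m)}\sup_D|g|$. Apply Jensen's formula, and then the Borel–Carathéodory inequality after dividing out the zeros. This gives:

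**(P)** The function of a patch has $O(m)$ zeros in $D$. Its argument varies by $O(m)$ along any segment or simple circular arc in $D$ that avoids the zeros.

### 4.4. Counting the zeros

Let $g$ be as in Theorem 2. Let $a$ be a finite endpoint of $S_j\cap\mathbb R$, and put $r_*=\min(1,\frac12\operatorname{width}S_j)$. Take a local model at $a$ containing $g$.

Among $r_*$ and the nonzero distances $|\sigma-a|\le r_*$ with $\sigma\in\Sigma$, choose representatives $\rho_1\ll\rho_2\ll\cdots$ of the classes of $\asymp$. Put $\rho_0=0$. For large fixed $C$, the annuli $C\rho_{i-1}<|u-a|<\rho_i/C$ satisfy the hypotheses of (S4).

It follows that $S_j\cap\mathbb R$ is covered by finitely many patches and by the real parts of finitely many ends. The ends come from these annuli and, if $S_j$ is wide, from $S_j$ itself. By (P), it remains to count the real zeros of these end functions $G$. They are real on the real axis.

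Put $P_\kappa=(R_\kappa-R_{-\kappa})/2i$ and $G_l=P_{\kappa_l}\cdots P_{\kappa_1}G$, with $G_0=G$. Each $G_l$ is real on the real axis and comes from an element of $\mathcal M_j$, or of $V_j$ in the case of an annulus. The last $G_l$ is zero, because $R_\kappa-1$ divides $P_\kappa$.

If $L<\infty$, choose $s_1\in[0,1]$ and $s_2\in[L-1,L]$ so that no nonzero $G_l$ vanishes on the lines $\operatorname{Re}w=s_1,s_2$. By (P), their arguments vary by $O(m)$ on the parts $\operatorname{Im}w=O(1)$ of these lines, and $G$ has $O(m)$ real zeros outside $[s_1,s_2]$.

If $L=\infty$, choose $s_1$ in the same way. For each $\nu$, let $\kappa$ be a common multiple of the $\kappa_l$. The difference equation and the growth condition express $G_l$ as a finite sum $\sum_r w^r\phi_r(e^{-2\pi w/\kappa})$, with each $\phi_r$ meromorphic at $0$. Thus each nonzero $G_l$ is asymptotic to a nonzero multiple of $w^re^{\beta w}$, with real $\beta\le Cm$. Take $s_2$ sufficiently large. Then $G$ has no real zeros beyond $s_2$, and the upward increment of $\arg G_l$ along a bounded part of $\operatorname{Re}w=s_2$ is at most $Cm$.

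Let $z(\cdot)$ count zeros on $[s_1,s_2]$ with multiplicity. Put $\kappa=\kappa_{l+1}$, and apply the argument principle to $G_l$ on $[s_1,s_2]\times[-\kappa,\kappa]$.

Suppose $G_{l+1}\not\equiv0$. On the horizontal sides, $\operatorname{Im}G_l=\pm G_{l+1}$. Each of them therefore contributes at most $\pi(z(G_{l+1})+1)$, and
$$z(G_l)\le z(G_{l+1})+O(m).$$
If $G_l$ has zeros on the horizontal sides, perturb $\kappa$ slightly. By Rouché's theorem this does not increase $z(P_\kappa G_l)$.

Suppose $G_{l+1}\equiv0$ and $G_l\not\equiv0$. Then $G_l$ is $2i\kappa$-periodic. On a slightly shifted rectangle the horizontal contributions cancel, so $z(G_l)=O(m)$.

Hence $z(G)=O(m)$, which proves Theorem 2. ∎

## 5. Proof of Theorem 1

### 5.1. Reductions

Suppose the theorem fails. Then there is a sequence of integrals $I$ with $Z\gg m$ zeros, counted with multiplicity, on compact intervals. We have $\lambda\to\lambda^*$, and in case (b) also $p\to p^*$. Changing signs, we assume $p_j>0$ on the ovals.

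In case (a) we may assume that $\lambda_0^*,\dots,\lambda_n^*$ are nonzero. Indeed, say $\lambda_1^*\ne0$. If $\lambda_j^*=0$ for some $j\ge1$, then $\lambda_j=0$, and we replace the factor $p_j^0$ by two factors $p_j^{\lambda_1}p_j^{-\lambda_1}$. If $\lambda_0^*=0$, we add the factor $1^{\lambda_1}$ with degree bound $1$. These changes multiply $m$ by at most a fixed constant.

Let $K=\{k\in\mathbb Z^n:k\cdot\lambda^*=0\}$ in case (a), and $K=0$ in case (b). Put
$$\Gamma=\mathbb Z^n/K,\qquad h(k)=2\pi k\cdot\lambda,\qquad h^*(k)=2\pi k\cdot\lambda^*.$$
In case (a), $h^*$ is injective.

The polynomial $\operatorname{Re}(\xi+i)^\mu$ has $\mu$ simple real zeros. Rescale near each zero of $I$. This shows that, for sufficiently small $\delta=\delta_\nu\ll1$, the function
$$I^\delta(x)=I(x+i\delta)+I(x-i\delta)$$
has at least $Z$ sign changes.

Sign changes persist under small perturbations of $(p,\lambda)$. Keeping $\eta$ and $l$, we may therefore assume that:

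- $\lambda\in K^\perp$ is rational;
- $(p,\lambda)$ is transversal;
- all complex zeros of $\theta$ are nondegenerate.

The last two conditions hold for generic $p$ by the Bertini–Sard theorem, since $(p,z)\mapsto\theta(z)$ is a submersion. Call such pairs *regular*. The denominators of $\lambda$ are uncontrolled, and in case (a) the polynomials may degenerate arbitrarily as $\nu\to\infty$.

### 5.2. The fixed topology

Let $X=\mathbb C^d\setminus\{p_1\cdots p_n=0\}$ and $\mathcal D=\mathbb{CP}^d\setminus X$. The winding numbers of the $p_j$ define a $\Gamma$-cover $\tilde X$ of $X$, on which $F=\sum\lambda_j\log p_j$ is single-valued.

Write $h(\Gamma)=2\pi\tau\mathbb Z$ with $\tau>0$, and put $\hat X=\tilde X/\ker h$. The fibre of $F:\hat X\to\mathbb C$ over $u$ is the affine variety
$$\{f=e^{u/\tau}\},\qquad f=\prod p_j^{\lambda_j/\tau}.$$
Let $t$ be the deck transformation of $\hat X$ that adds $2\pi i\tau$ to $F$. Then $T^k$ acts as $t^{h(k)/2\pi\tau}$. Tildes and hats will denote preimages in the two covers.

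Near a point of $\mathcal D$ there are coordinates in which $\theta=\sum\lambda_j\,dy_j/y_j$, summed over the components through that point. Each field $\lambda_j^{-1}y_j\partial_{y_j}$ is tangent to $\mathcal D$ and satisfies $\theta(v)=1$. A partition of unity gives a smooth field $v$ with these two properties away from the critical points of $F$.

The flows of the complex multiples of $v$ preserve $X$ and lift translations of the $u$-plane. Thus $F$ is a locally trivial fibration off its critical values, and Morse and Picard–Lefschetz theory apply as for a proper map.

Let $a_1<\dots<a_q$ be the real parts of the critical values, together with $0$. The number of critical points in $X$ is bounded by Bézout's theorem, so $q$ is fixed. Choose $x_j\in S_j\cap\mathbb R$, in $J$ whenever possible. Put
$$N_j=\{\operatorname{Re}F=x_j\}\subset X,\qquad W_j=\{x_{j-1}\le\operatorname{Re}F\le x_j\}\subset X.$$

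These sets form a definable family. Its parameters are a regular pair $(p,\lambda)$ with $\lambda\in K^\perp$ real, the list of critical points, and the $x_j$. By (T1), our sequence lies in one cell over which $X$ is trivial, together with its real locus and the subsets $N_j,W_j$. The cell is contractible, so the covers $\tilde X$ are trivialized too.

Consequently, **the homology groups of the $\tilde N_j$, the $\tilde W_j$ and their pairs are fixed finitely generated modules over the group ring of $\Gamma$.** We use rational or complex coefficients as convenient.

Choose a lift of each critical point $c$, continuously over the cell, and let $u_c$ be its critical value. By (T1), $\operatorname{Im}u_c=O(1)$.

The module $H_*(\tilde W_j,\tilde N_j)$ is concentrated in degree $d$. It is free on the Lefschetz thimbles $\Delta_c$ that run horizontally to the right from the points with $\operatorname{Re}u_c=a_j$. These thimbles vary continuously over the cell, so their classes are fixed. The same holds for the thimbles running to the left. It also holds for the class of the oval $\Lambda_{x_j}$, lifted using real logarithms.

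The space $H_j=H_{d-1}(\hat N_j;\mathbb C)$ is the homology of any fibre over $S_j$. Its dimension is finite for each $\nu$, but need not be bounded. Call a class in $H_j$ *standard* if it is the image of a fixed class in $H_{d-1}(\tilde N_j)$. Define
$$\mathcal M_j=\Big\{u\mapsto\int_{\gamma(u)}\omega\ :\ \gamma\in H_j\text{ standard}\Big\}.$$
This is a finitely generated $\mathbb C[\Gamma]$-module. It contains the continuation of $I$ whenever $J$ meets $S_j$. We now verify (S1)–(S5).

In case (b) we use one further observation. The zero set of $\theta^*$ is a compact analytic subset of $\mathbb C^d$, hence finite. Fix disjoint Milnor balls around its points. The critical points of $F$ tend to their centres. In each ball, the fibres of $F$ over a fixed small disc around the limiting critical value are transversal to the boundary sphere.

### 5.3. Difference equations: (S2)

We find $Q^\pm\in\mathbb Q[\Gamma]$ of the required form that annihilate $H_{d-1}(\tilde N)$, where $N=N_j$. By triangulation, $N$ retracts definably onto a compact polyhedron $N'$. Choose this deformation retraction in the fixed model. The chains of $\tilde N'$ form a finite free complex over $\mathbb Q[\Gamma]$.

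*Case (a).* The specialization of this complex to $\mathbb Q(t)$ is acyclic, because $H_*(\hat N)$ is finite-dimensional. Ranks can only drop under specialization. Hence the complex is also acyclic over the fraction field of $\mathbb Q[\Gamma]$, and a fixed $Q\ne0$ annihilates its homology.

Since $h^*$ is injective, $Q$ has a unique lowest term and a unique highest term with respect to $h^*$. Dividing by these terms gives $Q^+$ and $Q^-$.

*Case (b).* By compactness, we can choose $v$ so that $|(dp_j/p_j)(v)|\le C$ outside the Milnor balls of half size. Inside a ball, the arguments of the $p_j$ have bounded oscillation. Crossing the shell between a ball and its half takes time at least $c$. So the flow of $iv$ for time $Y$ changes these arguments by at most $C(1+Y)$. This flow preserves $N$ and raises $\operatorname{Im}F$ by $Y$.

By (T1), the arguments vary by $O(1)$ on each simplex of $N'$ and along the retraction. Compose the lifted flow with the retraction, and take an equivariant cellular approximation. On $(d-1)$-chains it is given by a matrix $A$ over $\mathbb Z[\Gamma]$ whose exponents satisfy
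$$|k|\le C(1+Y),\qquad h(k)\ge Y-C.$$

Take $Y=C+2$ and one sufficiently large $\nu$. Then all these exponents satisfy $h^*(k)\ge1$. Since $A$ induces the identity on homology, the Cayley–Hamilton theorem shows that $Q^+=\det(1-A)$ annihilates the fixed module $H_{d-1}(\tilde N)$. The reverse flow gives $Q^-$.

### 5.4. Growth: (S5)

For each $\nu$, the integrals are bounded in sectors at a nondegenerate critical value. It remains to consider $\operatorname{Re}u\to\pm\infty$. Put $p_0=1$, $e_0=1$, and
$$\varrho(z)=-\sum_{j=0}^n\log\frac{|p_j(z)|}{(1+|z|^2)^{e_j/2}}.$$

At the centre of its chart, the field $\lambda_j^{-1}y_j\partial_{y_j}$ changes $\varrho$ at rate at most $1/|\lambda_j|$. The same holds for its multiples by complex numbers of modulus one. Using small charts, we can therefore arrange that the corresponding flows of $v$ change $\varrho$ at rate at most a fixed integer $C$ near $\mathcal D$. The neighbourhood of $\mathcal D$ may depend on $\nu$.

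Hence, for large $|\operatorname{Re}u|$ and $|\operatorname{Im}u|\le Y$, the class $\gamma(u)$ is represented in
$$\{f=e^{u/\tau}\}\cap\{\varrho\le C|\operatorname{Re}u|+C_\nu\}.$$
For each $\nu$, these sets form a semialgebraic family in $e^{u/\tau}$. By semialgebraic triviality, $\gamma(u)$ is represented in them by one of finitely many semialgebraic families of cycles.

On these cycles, $|z|$ and $1/|p_j|$ are at most $C_\nu e^{C|\operatorname{Re}u|}$. By the Cauchy–Crofton formula, their volumes satisfy a bound of the same form. The form $\omega$ has norm at most $C_\nu e^{Cm|\operatorname{Re}u|}$ there. This proves (S5).

### 5.5. Crossing a line: (S1)

The following argument is modelled on the theory of infinite cyclic covers [M]. Consider the line $\operatorname{Re}u=a_j$, and put $\mathcal E=H_d(\hat W_j,\hat N_{j-1}\cup\hat N_j)$. For each $\nu$, the homology sequence of the triple gives
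$$0\to\bigoplus_c\mathbb C[t^{\pm1}]\Delta_c\to\mathcal E\to H_{j-1}\to0.$$
The last module is finite-dimensional, hence torsion. Each $U\in\mathcal E$ therefore has coordinates $\beta_c(U)\in\mathbb C(t)$ with respect to the $\Delta_c$. In the $c$-th coordinate, assign to $t^r$ the *height* $\operatorname{Im}u_c+2\pi\tau r$.

Let $\gamma\in H_{j-1}$, and let $y$ be a height at which there is no critical value on the line. Horizontal transport at height $y$ gives a class $\gamma_y\in H_j$ and a tube $U_y(\gamma)\in\mathcal E$ with boundary $\gamma_y-\gamma$.

**Lemma 4.** The expansion of $\beta_c(U_y(\gamma))$ at $t=0$ contains only terms of height greater than $y$. Its expansion at $t=\infty$ contains only terms of height less than $y$.

*Proof.* Work with one $\nu$, and put $y'=y+2\pi\tau r$. Consider the preimage of the rectangle $[x_{j-1},x_j]\times[y,y']$. Its homology relative to the preimage of the right side is generated by the thimbles of heights between $y$ and $y'$. So $U_y(\gamma)-U_{y'}(\gamma)$ is a combination of those thimbles.

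On the other hand, $U_{y'}(\gamma)=t^rU_y(t^{-r}\gamma)$. Since $H_{j-1}$ is finite-dimensional, the order of $\beta_c(U_{y'}(\gamma))$ at $t=0$ tends to infinity with $r$. This proves the first assertion. Letting $r\to-\infty$ proves the second. ∎

Now let $\gamma$ be standard. The corresponding sequence on $\tilde X$ provides a fixed relative class $U$ with boundary $\gamma'-\gamma$, where $\gamma'$ is standard. It also provides fixed $B_c^\pm\in\mathbb C[\Gamma]$ such that $Q^\pm U=\sum B_c^\pm\Delta_c$. Here $Q^\pm$ are the annihilators for $N_{j-1}$.

Write $U_y(\gamma)=U+\sum P_{c,y}\Delta_c$, with Laurent polynomials $P_{c,y}$ in $t$. Lemma 4 determines them:
$$P_{c,y}=-\Big[\frac{B_c^+}{Q^+}\Big]_{<y}-\Big[\frac{B_c^-}{Q^-}\Big]_{>y},\qquad \gamma_y=\gamma'+\sum_cP_{c,y}\,\partial\Delta_c.\tag{4}$$
Here $1/Q^\pm=\sum_{r\ge0}(1-Q^\pm)^r$, and the brackets retain the terms of the indicated heights.

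Let $|y|\le Y$, with $Y$ fixed. By (S2) and the bound $\operatorname{Im}u_c=O(1)$, each $P_{c,y}$ is a subsum of one fixed finite sum. Hence $\gamma_y$ is standard. It changes only at finitely many points $u_c+ih(k)$ with $k$ fixed. Each jump is a fixed linear combination of the corresponding vanishing cycles $T^k\partial\Delta_c$.

At every other critical value in this range, the class has trivial monodromy. Its integral is bounded there, so the singularity is removable. Crossing from right to left is symmetric. This proves (S1).

### 5.6. An eigenvalue estimate independent of the rank

The next lemma is a quantitative form of the Hodge-theoretic monodromy theorem; compare [S, SS]. We need a constant that does not depend on the rank.

**Lemma 5.** Pull back a family as in (T3) to the strip $0<\operatorname{Re}w<L$ by a nonconstant $i\kappa$-periodic holomorphic map. Let $\gamma\ne0$ be a flat section of its complex homology, defined off a discrete set, with $\gamma(w+i\kappa)=\mu\gamma(w)$. Then
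$$\big|\log|\mu|\big|\le C_d\,\kappa/L,$$
where $C_d$ depends only on $d$.

*Proof.* Take the smallest step of the weight filtration that contains $\gamma$. The image of $\gamma$ in the graded piece is a nonzero flat section $v=\sum v_r$ of a polarized variation of Hodge structure. Put $\phi=\|v\|^2$, using the Hodge norm.

The flat connection is $\nabla^h+A\,dw+A^*d\bar w$, where $\nabla^h$ is the metric connection and $A$ is the holomorphic Higgs field. The operator $A$ lowers the Hodge index by one. Flatness of $v$ gives
$$\partial\phi=-2\langle Av,v\rangle,\qquad\partial\bar\partial\phi=2S,\qquad S=\|Av\|^2+\|A^*v\|^2.$$
Also
$$|\langle Av_r,v_{r-1}\rangle|^2\le\tfrac12\big(\|Av_r\|^2+\|A^*v_{r-1}\|^2\big)\|v_r\|\|v_{r-1}\|.$$
There are at most $d$ consecutive indices, so $\sum\|v_r\|\|v_{r-1}\|\le\phi\cos\frac\pi{d+1}$. The Cauchy–Schwarz inequality now gives
$$|\partial\phi|^2\le\cos\tfrac{\pi}{d+1}\cdot\phi\,\partial\bar\partial\phi.$$

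Define $\epsilon>0$ by $1+\epsilon=1/\cos\frac\pi{d+1}$. The last inequality says that $\psi=\phi^{-\epsilon}$ is superharmonic. Being positive, $\psi$ extends superharmonically across the discrete exceptional set.

Put $b=2\epsilon\log|\mu|/\kappa$. Then $\psi(s+iy)e^{by}$ is $\kappa$-periodic in $y$. Its mean $\Psi(s)$ is positive and satisfies $\Psi''+b^2\Psi\le0$ on $(0,L)$, in the sense of distributions. Sturm comparison gives $|b|\le\pi/L$. ∎

### 5.7. Wide strips: (S3)

Let $S_j$ have width $L\gg1$, possibly infinite. For each $\nu$, let $H_j'\subset H_j$ be the $\mathbb C[t^{\pm1}]$-submodule generated by the images of fixed generators of $H_{d-1}(\tilde N_j)$. Let $\xi$ be an eigenvalue of $t$ on $H_j'$.

The operator $t$ is an automorphism of the integral homology. So $\xi$ is an algebraic unit, and all its conjugates $\xi'$ are eigenvalues of $t$ on $H_j$. Lemma 5 gives $|\log|\xi'||\le C\tau/L$. The character
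$$\chi(k)=\xi^{h(k)/2\pi\tau}$$
is therefore a point of height $O(1/L)\ll1$ on the fixed hypersurface $\{Q^+=0\}\subset\operatorname{Hom}(\Gamma,\mathbb G_m)$.

By (T2), $\chi$ lies in one of finitely many fixed torsion cosets on which $Q^+$ vanishes identically. On such a coset the constant term of $Q^+$ must cancel. By linear independence of characters, some other monomial $T^k$ of $Q^+$ is constant on the coset. Hence $\chi(k)^\ell=1$ for a fixed $\ell$.

A nonzero root of a Laurent polynomial with at most $r$ terms has multiplicity less than $r$. Let $r$ be the number of terms of $Q^+$, and apply this to its specialization in $t$. It follows that $\prod_k(T^{\ell k}-1)^r$ annihilates $H_j'$, where $k$ runs over the exponents of $Q^+-1$. These exponents are positive, so (S3) holds.

### 5.8. Local models: (S4)

A sum of local models is a local model. It thus suffices to treat the integral of a rational standard class $\gamma$.

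Choose a noncritical height $y^*$ with $y^*-\operatorname{Im}b\ll1$. Use transport at this height to identify the spaces $H_i$ for the strips at distance $\ll1$ from $b$. By §5.5, this identifies their standard classes.

By (4), crossing a line at another height $y$ with $y-y^*\ll1$ changes a standard class by a fixed combination of the classes
$$T^k\partial\Delta_c,\qquad k\text{ fixed},\quad u_c+ih(k)-b\ll1.\tag{5}$$

*Case (a).* Since $h^*$ is injective, there is at most one such $k$ for each $c$. Let $V$ be the span of $\gamma$ and the finitely many classes (5).

*Case (b).* Finitely many classes (5) occur in the jumps of $\gamma$. Their critical points lie in finitely many lifted Milnor balls. Let $V$ be the span of $\gamma$ and all the vanishing cycles of these balls, which are standard. Near $b$, a vanishing cycle of one ball can be transported inside that ball. Its jumps therefore involve only the thimbles of that ball.

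In both cases $V$ is finite-dimensional and is preserved by all these crossings. Let $\Sigma$ consist of the jump points of a basis of $V$ that lie at distance $\ll1$ from $b$. Choose a disc $\mathbb D$ of fixed radius that avoids the other jump points and the lines not at distance $\ll1$ from $b$. The integrals of the classes in $V$ then satisfy condition 1 of (S4).

Now take an annulus as in condition 2. Its monodromy $M$ acts on $V$ by a fixed matrix. For each $\nu$, the span of our generators is a rational $M$-invariant subspace of the fibre homology. The eigenvalues of $M$ on this subspace form a Galois-stable set of algebraic integers, contained in a fixed finite set.

These classes have trivial monodromy around all critical values inside the annulus. So Lemma 5 applies in a logarithmic coordinate, with $\kappa=2\pi$ and $L=\log(r_2/r_1)\gg1$. It gives $\log|\mu|\ll1$ for each eigenvalue $\mu$. As $\mu$ belongs to a fixed finite set, $|\mu|=1$.

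By Kronecker's theorem, the eigenvalues are roots of unity. Their orders and $\dim V$ are bounded, so $(M^\ell-1)^\ell=0$ for some fixed $\ell$. This proves (S4).

### 5.9. Conclusion

The modules $\mathcal M_j$ form a system. So do the modules
$$\{g_1(u+i\delta)+g_2(u-i\delta):g_1,g_2\in\mathcal M_j\},$$
since (S1)–(S5) are preserved by bounded vertical translations and by sums.

On each strip that meets $J$, the function $I^\delta$ is a nonzero element of the new module, and it is real on the real axis. By Theorem 2, it has $O(m)$ real zeros in that strip. At most $q$ further sign changes lie on the dividing lines. Hence
$$Z\le q+O(m)=O(m),$$
which contradicts $Z\gg m$. Theorem 1 is proved. ∎
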